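\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathsf W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Limits of Dimension Reduction in Wasserstein Space\\ via Overlapping Hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether the quadratic Wasserstein distances among probability measures on $\R^k$ can be reproduced, up to a constant factor, by measures on a space of much smaller dimension $d$. Arbitrary nonlinear maps of measures are allowed. Dimension three is known to suffice for the square root of every finite metric, and the known obstructions do not depend on $d$. We prove that some finite families require distortion at least $c(k/d)^{1/4}$, and that $n$ measures can require $d=\Omega(\log n)$ for constant distortion. The hard families come from flat tori, so no Wasserstein space over a fixed $\R^d$ is universal for nonnegative curvature. The proof treats the measures as hypotheses and bounds the cost of moving them until they overlap. We also give a matching embedding, which shows that the exponent $1/4$ is exact for these tori in every fixed dimension $d\ge3$.
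\end{abstract}

\section{Introduction}

Dimension reduction is a basic tool in geometry and data analysis. For points in Euclidean space, the Johnson--Lindenstrauss lemma \cite{JL} preserves all distances among $n$ points in dimension $O(\log n)$. When the data are probability measures compared in the Wasserstein distance, the corresponding question concerns the space that carries the measures. Given finitely many measures on $\R^k$, can one find measures on $\R^d$, with $d\ll k$, that have nearly the same pairwise distances? The question arises when distributions are projected before they are compared \cite{NWR,ISZ}, and when low-dimensional Wasserstein spaces serve as targets for learned embeddings \cite{FMS}.

\subsection{Why the dimension is hard to detect}

Write $\cP_2(\R^d)$ for the quadratic Wasserstein space over $\R^d$. It is infinite-dimensional for every $d$, and $\cP_2(\R)$ already contains every finite Euclidean set isometrically. Volume arguments therefore say nothing about $d$. Andoni, Naor and Neiman \cite{ANN} proved that $\cP_2(\R^3)$ contains the square root of every finite metric almost isometrically. Their result suggests that dimension three might be as good as any other.

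The known obstructions to embedding in $\cP_2(\R^d)$, $d\ge3$, such as Markov type and metric cotype, come from nonnegative curvature \cite{Ohta,ANN,Zol,SZ}. They hold in all dimensions with the same constants, so they cannot tell one dimension from another. When the dimension is unrestricted, Wasserstein spaces and compact flat manifolds have the same finite subsets, up to arbitrarily small distortion \cite{Zol2}. These works leave open whether a bounded dimension suffices, although they do not pose the question in this form. To our knowledge, no lower bound on the distortion that grows with $k$ was known for any fixed $d\ge2$.

\subsection{Contributions}

We show that a bounded dimension does not suffice. For all $k\ge d$, some finite subset of $\cP_2(\R^k)$ requires distortion at least $c(k/d)^{1/4}$ in $\cP_2(\R^d)$, where $c$ is a universal constant. Constant distortion thus requires $d$ to be proportional to $k$, which is the best possible conclusion. In terms of the number $n$ of measures, distortion $D$ can require $d\ge c\log n/(D^4\log D)$.

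These bounds follow from a Poincar\'e inequality for maps into $\cP_2(\R^d)$ whose constant depends on $d$. Its proof has parallels with two ideas in the robust test of Xie, Gao and Xie \cite{XGX}. The first is that the power of a robust test is governed by the overlap that can be created by moving mass within Wasserstein balls. The second is that a test given on the supports can be extended to the whole space by an envelope. We regard the image of an embedding as a family of hypotheses. We then prove that the squared radius needed to make them all overlap grows at most linearly in $d$. This is the only step in which the dimension appears.

Finally, we construct an embedding of finite subsets of flat tori into $\cP_2(\R^3)$. For the $N$-dimensional tori in our lower bound, the optimal distortion is of order exactly $N^{1/4}$ in each fixed dimension $d\ge3$. In Hilbert space the same tori require distortion of order at least $N^{1/2}$.

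\subsection{Related work}

The closest work is \cite{ANN}, whose authors point out the need for new invariants that obstruct embeddings into Wasserstein spaces. Our construction in $\R^3$ builds on their idea of curves along which transport is almost free. Kloeckner \cite{Klo} showed that $\R^{d+1}$ does not embed isometrically in $\cP_2(\R^d)$, but this obstruction disappears on finite sets. Random projections preserve Wasserstein distances in a dimension logarithmic in the total number of atoms \cite{ISZ}. Our lower bound applies to all maps and places no limit on the number of atoms.

Khot and Naor \cite{KN} used Fourier analysis to show that flat tori can embed poorly in Hilbert space, and nearly matching upper bounds appear in \cite{HR,ART}. Our instances are tori of the same kind, chosen by a standard averaging argument for lattices \cite{Loe}. Recent work treats the opposite direction, in which Wasserstein spaces are embedded into linear spaces \cite{GORY,LM}.

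Several ingredients are classical. The smooth test in Lemma~\ref{lem:test} is Minty's parametrization of a monotone map \cite{Minty}, and it plays the role of the comparison between $\W$ and a negative Sobolev norm \cite{Peyre}. We use the semigroup gradient bound of \cite{BGL} and an $L^4$ Poincar\'e inequality in the spirit of \cite{Mat}. In the upper bound we linearize Lipschitz functions by averaging over a large box, as in Bourgain's discretization method \cite{Bou}.

\subsection{Organization}

Section~\ref{sec:setup} formulates the problem. Section~\ref{sec:poincare} develops the Poincar\'e inequality. Section~\ref{sec:dim} derives the lower bounds and the matching embedding. Section~\ref{sec:conc} discusses what remains open. All proofs are in the appendix.

\section{Wasserstein Dimension Reduction}\label{sec:setup}

Let $\cP_2(\R^d)$ be the set of Borel probability measures on $\R^d$ with finite second moment, with the metric
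\[
\W(\mu,\nu)^2=\min_{\pi}\int|z-z'|^2\,d\pi(z,z'),
\]
where $\pi$ ranges over the couplings of $\mu$ and $\nu$. We use the same formula for finite measures of equal mass. The letters $c$ and $C$ denote positive universal constants, which may change from line to line.

\subsection{Distortion}

\begin{definition}[Distortion]
A map $x\mapsto\mu_x$ from a finite metric space $(X,\varrho)$ to $\cP_2(\R^d)$ has distortion at most $D$ if there is $a>0$ such that
\[
a\varrho(x,y)\le\W(\mu_x,\mu_y)\le Da\varrho(x,y),\qquad x,y\in X.
\]
We write $c_d(X)$ for the infimum of $D$ over all such maps.
\end{definition}

\subsection{Random walk formulation}

Let $\Gamma$ be a finite abelian group and let $h_1,\dots,h_N\in\Gamma$. The symbol $\E_x$ denotes the uniform average over $\Gamma$. For a function $f$ from $\Gamma$ to a Euclidean space, put
\[
\partial_if(x)=f(x+h_i)-f(x),\qquad |\partial f|^2=\sum_{i=1}^N|\partial_if|^2,\qquad \cL=\frac12\sum_{i=1}^N\partial_i^*\partial_i .
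\]
Then $P_t=e^{-t\cL}$ is given by $P_tf(x)=\E f(x+\xi_t)$, where the walk $\xi_t$ starts at $0$ and makes each of the jumps $\pm h_i$ at rate $1/2$. A character $\chi$ of $\Gamma$ is an eigenfunction of $\cL$ with eigenvalue $\lambda_\chi=\sum_i(1-\operatorname{Re}\chi(h_i))$.

\begin{definition}[Mixing generators]
The elements $h_1,\dots,h_N$ are $\tau$-mixing if $\sum_{\chi\ne1}e^{-\tau\lambda_\chi}\le e^{-N}$.
\end{definition}

In this case every nontrivial eigenvalue is at least $N/\tau$. Fourier inversion also gives
\begin{equation}\label{eq:mix}
\big|\,|\Gamma|\,\mathbb P(\xi_t=x)-1\big|\le\sum_{\chi\neq1}e^{-t\lambda_\chi}\le e^{-Nt/\tau},\qquad t\ge\tau,\ x\in\Gamma .
\end{equation}
For a family $(\mu_x)_{x\in\Gamma}$ in $\cP_2(\R^d)$, define the mixture and the energy by
\[
\bar\mu=\E_x\mu_x,\qquad \cE=\sum_{i=1}^N\E_x\W(\mu_x,\mu_{x+h_i})^2 .
\]
We want to bound the average distance $\E_{x,y}\W(\mu_x,\mu_y)^2$ by a multiple of $\cE$.

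\subsection{Comparison with the Markov type bound}

Wasserstein space has Markov type $2$ with constant $1$ (Lemma~\ref{lem:markov}). The walk makes $Nt$ jumps on average by time $t$, and each jump has mean cost $\cE/N$. Conditioning on the number of jumps gives
\begin{equation}\label{eq:markov}
\E\,\W(\mu_x,\mu_{x+\xi_t})^2\le t\,\cE .
\end{equation}
With \eqref{eq:mix}, this yields $\E_{x,y}\W(\mu_x,\mu_y)^2\le2\tau\cE$ in every dimension. For maps into Hilbert space, the spectral gap gives the much smaller constant $\tau/N$. We will show that for fixed $d$ the leading constant is at most a multiple of $\tau/\sqrt N$, the geometric mean of the two.

\section{Overlapping Hypotheses and a Poincar\'e Inequality}\label{sec:poincare}

The argument has three steps. In Section~\ref{sec:test} we express the distance from $\mu_x$ to $\bar\mu$ through a smooth test function. In Section~\ref{sec:lfd} we show that no Lipschitz statistic can be much larger under $\mu_x$ than under $\bar\mu$. In Section~\ref{sec:combine} we combine the tests across $x$. The spectral gap can be applied to integrals against the fixed measure $\bar\mu$, and the second step lets us replace $\mu_x$ by $\bar\mu$.

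\subsection{A smooth test for two measures}\label{sec:test}

Kantorovich potentials need not be differentiable. Passing to an envelope gives a test on the whole space that is smooth and loses only a constant factor.

\begin{lemma}[Smooth test]\label{lem:test}
Let $\mu,\nu$ be measures on $\R^d$ with equal finite mass and finite second moments. There is a differentiable function $u:\R^d\to\R$, with $\nabla u$ $2$-Lipschitz, such that
\[
\int u\,d(\mu-\nu)\ge\frac12\W(\mu,\nu)^2,\qquad
\max\Big\{\int|\nabla u|^2d\mu,\int|\nabla u|^2d\nu\Big\}\le4\W(\mu,\nu)^2 .
\]
\end{lemma}

\subsection{Least favorable distributions for a family}\label{sec:lfd}

Suppose that measures which are neighbors for a rapidly mixing chain are at distance about $\Delta$. The measures may still be mutually singular and far from their mixture. The next lemma shows that they are nevertheless close to measures dominated by a multiple of the mixture.

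\begin{lemma}[Overlap]\label{lem:overlap}
Let $(x,y)$ be a random pair in $\Gamma$ with uniform marginals. Assume that the operator $Af(x)=\E[f(y)\mid x]$ satisfies $\|A-\E\|_{L^2\to L^2}\le1/e$. Put $\Delta^2=\E\,\W(\mu_x,\mu_y)^2$. Then for every family of $1$-Lipschitz functions $G_x:\R^d\to[0,\infty)$,
\[
\E_x\int G_x^2\,d\mu_x\le72\,\E_x\int G_x^2\,d\bar\mu+Cd\Delta^2 .
\]
\end{lemma}

To see the connection with robust testing, let the measures be finitely supported. Linear programming duality gives
\[
\min_{\nu\le72\bar\mu}\W(\mu_x,\nu)^2=\max_{\varphi\ge0}\Big\{\int\min_{z'\in\operatorname{supp}\bar\mu}\big[\varphi(z')+|z-z'|^2\big]\,d\mu_x(z)-72\int\varphi\,d\bar\mu\Big\},
\]
where $\nu$ is a probability measure. The square root of the inner minimum is $1$-Lipschitz, and it is at most $\sqrt\varphi$ on the support of $\bar\mu$. Lemma~\ref{lem:overlap} therefore provides measures $\nu_x\le72\bar\mu$ with $\E_x\W(\mu_x,\nu_x)^2\le Cd\Delta^2$. They play the part of the least favorable distributions of \cite{XGX}: every test of $\nu_x$ against $\bar\mu$ has total error at least $1/72$.

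\subsection{Combining the tests across the family}\label{sec:combine}

We combine the tests with the operator $Rf=\int_0^\infty P_t(f-\E f)\,dt$, which satisfies $\cL Rf=f-\E f$.

\begin{lemma}[Gradient bounds]\label{lem:resolvent}
If $h_1,\dots,h_N$ are $\tau$-mixing, then every $f:\Gamma\to\R^d$ satisfies
\[
\E_x|\partial Rf|^2\le\frac{2\tau}{N}\,\E_x|f|^2,\qquad \max_x|\partial Rf|\le5\sqrt\tau\,\max_x|f| .
\]
\end{lemma}

The first bound will control the mass that overlaps, and the second the cost of creating the overlap. Together they give our main inequality.

\begin{thm}[Poincar\'e inequality]\label{thm:poincare}
If $h_1,\dots,h_N$ are $\tau$-mixing, then for every $d\ge1$ and every family $(\mu_x)_{x\in\Gamma}$ in $\cP_2(\R^d)$,
\[
\E_{x,y}\W(\mu_x,\mu_y)^2\le C\Big(\tau\sqrt{\frac dN}+\sqrt\tau\Big)\sum_{i=1}^N\E_x\W(\mu_x,\mu_{x+h_i})^2 .
\]
\end{thm}

The inequality is quadratic, so it also holds in Pythagorean products of copies of $\cP_2(\R^d)$.

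\section{Dimension Bounds}\label{sec:dim}

\subsection{Hard instances}

Let $n$ be prime, $\Gamma=\Z/n\Z$ and $h\in\Gamma^N$ nonzero. Define the lattice
\[
\Lambda=\{w\in\Z^N:\langle h,w\rangle\equiv0\bmod n\}.
\]
The map $w\mapsto\langle h,w\rangle$ identifies $\Z^N/\Lambda$ with $\Gamma$. Thus $\Gamma$ is a subset of the flat torus $\mathbb T=\R^N/\Lambda$. Let $\varrho$ denote the metric of $\mathbb T$, and note that $\varrho(x,x+h_i)\le1$.

\begin{lemma}[Instances]\label{lem:instance}
Let $N\ge2$ and let $n$ be a prime with $m:=n^{1/N}\ge100$. There is a choice of $h$ for which:
\begin{itemize}
\item[(i)] $h_1,\dots,h_N$ are $64m^2$-mixing;
\item[(ii)] $\E_{x,y}\varrho(x,y)^2\ge3m^2N/400$;
\item[(iii)] every nonzero vector of $\Lambda$ has length at least $m\sqrt N/10$, and $\mathbb T$ has diameter at most $33m\sqrt N$;
\item[(iv)] $(\Gamma,\varrho)$ embeds in $\cP_2(\R^{2N})$ with distortion at most $\pi/2$.
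\end{itemize}
\end{lemma}

Suppose $\Gamma$ embeds in $\cP_2(\R^d)$ with distortion at most $D$. Then $\cE\le D^2a^2N$, while the average squared distance is at least $3a^2m^2N/400$. Theorem~\ref{thm:poincare} gives
\begin{equation}\label{eq:dist}
\frac{c}{c_d(\Gamma)^2}\le\sqrt{\frac dN}+\frac1m .
\end{equation}

\subsection{Lower bounds}

Two choices of $m$ and $N$ in \eqref{eq:dist} give the following.

\begin{thm}[No dimension reduction]\label{thm:lower}
There is a universal constant $c>0$ with the following properties.
\begin{itemize}
\item[(i)] For all $k\ge d\ge1$ there is a finite set $X\subset\cP_2(\R^k)$ with $c_d(X)\ge c(k/d)^{1/4}$.
\item[(ii)] For all $n\ge2$ and $D\ge2$ there are $k$ and an $n$-point set $X\subset\cP_2(\R^k)$ such that $c_d(X)\le D$ implies
\[
d\ge\frac{c\log n}{D^4\log D}.
\]
\end{itemize}
\end{thm}

In particular, $\cP_2(\ell_2)$ admits no bi-Lipschitz embedding into $\cP_2(\R^d)$ for any finite $d$.

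\subsection{A matching embedding in three dimensions}

The embedding of \cite{ANN} takes the square root of all distances, so it expands the smallest ones most. On a flat torus we can preserve distances below a scale $\sigma$ and take square roots only above it.

\begin{thm}[Embedding of flat tori]\label{thm:upper}
Let $(\mathbb T,\varrho)$ be an $N$-dimensional flat torus whose lattice has shortest nonzero vector of length $\rho$, and put $\sigma=\rho/(32\sqrt N)$. For every finite $X\subset\mathbb T$, the metric $\min\{\varrho,\sqrt{\sigma\varrho}\}$ on $X$ embeds in $\cP_2(\R^3)$ with distortion at most $C$.
\end{thm}

The construction uses heavy curves separated by unit gaps. Crossing an empty gap has a cost linear in the mass moved. We place a small density, depending smoothly on $x$, in the gaps that short moves from $x$ will use. For those moves the cost becomes quadratic.

\begin{cor}[Exact order]\label{cor:sharp}
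For each $N\ge2$ there is an $N$-dimensional flat torus $\mathbb T_N$ such that, for every $d\ge3$,
\[
c\,(N/d)^{1/4}\le\sup\{c_d(X):X\subset\mathbb T_N\text{ finite}\}\le CN^{1/4}.
\]
\end{cor}

Flat tori have nonnegative curvature. Hence no $\cP_2(\R^d)$ contains all finite subsets of nonnegatively curved spaces with bounded distortion.

\section{Conclusions and Discussions}\label{sec:conc}

We have shown that the finite subsets of $\cP_2(\R^d)$, taken up to constant distortion, determine $d$ within a constant factor. The reason is statistical. In low dimension, a well-connected family of hypotheses can be made to overlap by short moves of mass, and overlapping measures obey the Poincar\'e inequality of Hilbert space.

Our results leave several questions open. The lower bound is finite for each pair $(k,d)$, so it does not decide whether $\cP_2(\R^{d+1})$ embeds in $\cP_2(\R^d)$ with some finite distortion when $d\ge2$. Corollary~\ref{cor:sharp} is tight for fixed $d$, and distortion $\pi/2$ is attained on the instances at $d=2N$, but we have no matching embedding in between. We do not know whether dimension $O(\log n)$ suffices for every family of $n$ measures. Lastly, Lemma~\ref{lem:test} is specific to the quadratic cost, and we have not treated other exponents.

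\begin{thebibliography}{99}\small
\bibitem{ART} I. Agarwal, O. Regev and Y. Tang. Nearly optimal embeddings of flat tori. \emph{APPROX/RANDOM}, 2020.
\bibitem{ANN} A. Andoni, A. Naor and O. Neiman. Snowflake universality of Wasserstein spaces. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51:657--700, 2018.
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{Ball} K. Ball. Markov chains, Riesz transforms and Lipschitz maps. \emph{Geom. Funct. Anal.} 2, 1992.
\bibitem{Bou} J. Bourgain. Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms. \emph{Lecture Notes in Math.} 1267, 1987.
\bibitem{FMS} C. Frogner, F. Mirzazadeh and J. Solomon. Learning embeddings into entropic Wasserstein spaces. \emph{ICLR}, 2019.
\bibitem{GORY} C. Gartland, M. Ostrovskii, Y. Rabani and R. Young. $L_1$-distortion of earth mover distances and transportation cost spaces on high dimensional grids. arXiv:2602.19434, 2026.
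\bibitem{HR} I. Haviv and O. Regev. The Euclidean distortion of flat tori. \emph{J. Topol. Anal.} 5, 2013.
\bibitem{ISZ} Z. Izzo, S. Silwal and S. Zhou. Dimensionality reduction for Wasserstein barycenter. \emph{NeurIPS}, 2021.
\bibitem{JL} W. Johnson and J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.} 26, 1984.
\bibitem{KN} S. Khot and A. Naor. Nonembeddability theorems via Fourier analysis. \emph{Math. Ann.} 334, 2006.
\bibitem{Klo} B. Kloeckner. A geometric study of Wasserstein spaces: Euclidean spaces. \emph{Ann. Sc. Norm. Super. Pisa} 9, 2010.
\bibitem{LM} C. Letrouit and Q. M\'erigot. Embedding large subsets of Wasserstein spaces into Banach spaces. arXiv:2610.12029, 2026.
\bibitem{Loe} H.-A. Loeliger. Averaging bounds for lattices and linear codes. \emph{IEEE Trans. Inform. Theory} 43, 1997.
\bibitem{Mat} J. Matou\v sek. On embedding expanders into $\ell_p$ spaces. \emph{Israel J. Math.} 102:189--197, 1997.
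\bibitem{Minty} G. Minty. Monotone (nonlinear) operators in Hilbert space. \emph{Duke Math. J.} 29, 1962.
\bibitem{Moreau} J.-J. Moreau. Proximit\'e et dualit\'e dans un espace hilbertien. \emph{Bull. Soc. Math. France} 93, 1965.
\bibitem{NWR} J. Niles-Weed and P. Rigollet. Estimation of Wasserstein distances in the spiked transport model. arXiv:1909.07513, 2019.
\bibitem{Ohta} S. Ohta. Markov type of Alexandrov spaces of non-negative curvature. \emph{Mathematika} 55, 2009.
\bibitem{Peyre} R. Peyre. Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance. \emph{ESAIM Control Optim. Calc. Var.} 24, 2018.
\bibitem{SZ} L. Sun and Y. Zhang. The linear scale in metric cotype for Alexandrov spaces of nonnegative curvature. arXiv:2609.08754, 2026.
\bibitem{Vil} C. Villani. \emph{Topics in Optimal Transportation}. AMS, 2003.
\bibitem{XGX} L. Xie, R. Gao and Y. Xie. Robust hypothesis testing with Wasserstein uncertainty sets. arXiv:2105.14348, 2021.
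\bibitem{Zol} V. Zolotov. Markov type constants, flat tori and Wasserstein spaces. arXiv:1610.04886, 2016.
\bibitem{Zol2} V. Zolotov. Finite flat spaces. \emph{Mathematika} 65, 2019.
\end{thebibliography}

\appendix

\section{Proofs for Section~\ref{sec:poincare}}

\subsection{Proof of Lemma~\ref{lem:test}}

Let $\pi$ be an optimal coupling. Take $\psi$ from Lemma~\ref{lem:ks} and its envelope $\tilde\psi$ from Lemma~\ref{lem:moreau}. Set $u(w)=|w|^2-\tilde\psi(2w)$. Then $\nabla u(w)=2w-2\nabla\tilde\psi(2w)$ is $2$-Lipschitz, and
\[
\nabla u\Big(\frac{z+z'}2\Big)=z-z'\qquad\text{for $\pi$-almost every }(z,z').
\]
Integrating along the segment from $z'$ to $z$ gives
\[
u(z)-u(z')\ge|z-z'|^2\int_{-1/2}^{1/2}(1-2|r|)\,dr=\frac12|z-z'|^2 .
\]
The Lipschitz bound also gives $|\nabla u(z)|,|\nabla u(z')|\le2|z-z'|$. Since $u$ has at most quadratic growth, we may integrate these inequalities against $\pi$. \qed

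\subsection{Proof of Lemma~\ref{lem:overlap}}

\paragraph{Step 1} A kernel.

Let $I(\gamma)=\int_{\R^d}(1-|z|^2)_+^\gamma dz$ and $\beta=d+4$. Put $K(z)=(1-|z|^2)_+^\beta/I(\beta)$ and $\kappa=K^{1/4}$. The function $\kappa$ is radial and continuously differentiable. Two integrations by parts in $z_1$ give
\[
\int\Big|\frac{\partial\kappa}{\partial z_1}\Big|^4=\frac{\beta^4}{16\,I(\beta)}\int z_1^4(1-|z|^2)_+^{\beta-4}dz=\frac{3\beta^4}{64(\beta-3)(\beta-2)}\cdot\frac{I(\beta-2)}{I(\beta)} .
\]
The beta integral gives
\[
\frac{I(\beta-2)}{I(\beta)}=\frac{(\beta+d/2)(\beta-1+d/2)}{\beta(\beta-1)}\le\frac94 ,
\]
so the previous integral is at most $Cd^2$. Also $|a-b|^4\le a^4+b^4$ for $a,b\ge0$. For $\ell>0$ put $K_\ell(z)=\ell^{-d}K(z/\ell)$ and $\kappa_\ell=K_\ell^{1/4}$. We conclude that
\begin{equation}\label{eq:kernel}
\int|\kappa_\ell(w-z)-\kappa_\ell(w-z')|^4dw\le C\min\Big\{\frac{d^2|z-z'|^4}{\ell^4},1\Big\}.
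\end{equation}

\paragraph{Step 2} Overlap at scale $\ell$.

Since $\|A-\E\|_{L^\infty\to L^\infty}\le2$, the Riesz--Thorin theorem gives $\|A-\E\|_{L^4\to L^4}\le\sqrt{2/e}<1$. For $f:\Gamma\to\R$ we have $f-\E f=(f-Af)+(A-\E)(f-\E f)$. With Jensen's inequality, this implies
\begin{equation}\label{eq:L4}
\E|f-\E f|^4\le C\,\E|f-Af|^4\le C\,\E|f(x)-f(y)|^4 .
\end{equation}
Define
\[
f_x(w)=(K_\ell*\mu_x)(w)^{1/4}=\|\kappa_\ell(w-\cdot)\|_{L^4(\mu_x)},\qquad e_x(w)=|f_x(w)-\E_yf_y(w)|^4 .
\]
By Jensen's inequality $(\E_yf_y)^4\le K_\ell*\bar\mu$, and therefore
\begin{equation}\label{eq:dom}
K_\ell*\mu_x\le8\,K_\ell*\bar\mu+8\,e_x .
\end{equation}
Let $(z,z')$ be drawn from an optimal coupling of $\mu_x$ and $\mu_y$, given the random pair $(x,y)$. Then $\E|z-z'|^2=\Delta^2$. Minkowski's inequality gives
\[
\E|f_x(w)-f_y(w)|^4\le\E|\kappa_\ell(w-z)-\kappa_\ell(w-z')|^4 .
\]
Apply \eqref{eq:L4} for each $w$, integrate over $w$, and use \eqref{eq:kernel}. This yields
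\begin{equation}\label{eq:excess}
\E_x\int e_x(w)\,dw\le C\,\E\min\Big\{\frac{d^2|z-z'|^4}{\ell^4},1\Big\}.
\end{equation}

\paragraph{Step 3} Integration over scales.

The kernel $K_\ell$ is a probability density supported in the ball of radius $\ell$, and $G_x$ is $1$-Lipschitz. By \eqref{eq:dom},
\[
\mu_x(G_x>3\ell)\le\int_{\{G_x>2\ell\}}K_\ell*\mu_x\le8\,\bar\mu(G_x>\ell)+8\int e_x .
\]
Multiply by $18\ell$, integrate over $\ell>0$, and average over $x$. The left side becomes $\E_x\int G_x^2d\mu_x$, and the first term on the right becomes $72\,\E_x\int G_x^2d\bar\mu$. For the last term, use \eqref{eq:excess} and the identity
\[
\int_0^\infty\ell\min\{a^4/\ell^4,1\}\,d\ell=a^2
\]
with $a=\sqrt d\,|z-z'|$. That term is at most $Cd\Delta^2$. \qed

\subsection{Proof of Lemma~\ref{lem:resolvent}}

The spectral gap is at least $N/\tau$, so
\[
\E|\partial Rf|^2=2\,\E\langle Rf,f-\E f\rangle\le\frac{2\tau}N\E|f|^2 .
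\]
For the second bound, note that every $g:\Gamma\to\R^d$ satisfies
\[
2\langle g,\cL g\rangle-\cL|g|^2=\frac12\sum_{i,\pm}|g(\cdot\pm h_i)-g|^2\ge\frac12|\partial g|^2 .
\]
Since $\partial_i$ commutes with $P_r$, Jensen's inequality gives
\[
\frac{d}{dr}P_r|P_{t-r}f|^2\ge\frac12P_r|\partial P_{t-r}f|^2\ge\frac12|\partial P_tf|^2 .
\]
Integrating over $r\in[0,t]$ shows that $|\partial P_tf|\le\sqrt{2/t}\,\max|f|$. For $t\ge2\tau$, apply this bound at time $\tau$ to $P_{t-\tau}(f-\E f)$ and use \eqref{eq:mix}:
\[
|\partial P_tf|\le\sqrt{2/\tau}\;e^{-(t-\tau)/\tau}\max|f| .
\]
Integrating the first bound over $(0,2\tau)$ and the second over $(2\tau,\infty)$ gives the constant $(4+\sqrt2/e)\sqrt\tau\le5\sqrt\tau$. \qed

\subsection{Proof of Theorem~\ref{thm:poincare}}

Put $V=\E_x\W(\mu_x,\bar\mu)^2$. By the triangle inequality, the left side of the theorem is at most $4V$. Let $u_x$ be the test of Lemma~\ref{lem:test} for the pair $(\mu_x,\bar\mu)$, and put $v_x=\nabla u_x$. Then
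\begin{equation}\label{eq:tests}
V\le2\,\E_x\int u_x\,d(\mu_x-\bar\mu),\qquad \E_x\int|v_x|^2d\bar\mu\le4V .
\end{equation}

Let $R$, $\cL$ and $\partial_i$ act on the variable $x$, with $z\in\R^d$ fixed. They form finite linear combinations, so they commute with $\nabla$. With $\bar u=\E_xu_x$, we have
\[
\E_x\int u_x\,d(\mu_x-\bar\mu)=\E_x\int(u_x-\bar u)\,d\mu_x,\qquad u-\bar u=\cL Ru .
\]
Summation by parts in \eqref{eq:tests} gives
\begin{equation}\label{eq:parts}
V\le\sum_{i=1}^N\E_x\int(\partial_iRu)_x\,d(\mu_{x+h_i}-\mu_x).
\end{equation}

Define $G_x(z)=|\partial Rv|(x,z)$. Apply the second bound of Lemma~\ref{lem:resolvent} to the function $x\mapsto v_x(z)-v_x(z')$, whose norm is at most $2|z-z'|$. It follows that the vector $((\partial_iRv)_x(z))_{i\le N}$ is $10\sqrt\tau$-Lipschitz in $z$. The same then holds for $G_x$, and
\[
(\partial_iRu)_x(z')-(\partial_iRu)_x(z)\le|(\partial_iRv)_x(z)|\,|z'-z|+5\sqrt\tau\,|z'-z|^2 .
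\]
Integrate this against an optimal coupling of $\mu_x$ and $\mu_{x+h_i}$. By \eqref{eq:parts} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
V\le\cE^{1/2}\Big(\E_x\int G_x^2\,d\mu_x\Big)^{1/2}+5\sqrt\tau\,\cE .
\end{equation}

We now apply Lemma~\ref{lem:overlap} to the functions $G_x/(10\sqrt\tau)$ and the pair $(x,x+\xi_{\tau/N})$. Here $A=P_{\tau/N}$ satisfies $\|A-\E\|_{L^2\to L^2}\le1/e$, and $\Delta^2\le\tau\cE/N$ by \eqref{eq:markov}. Hence
\[
\E_x\int G_x^2\,d\mu_x\le72\int\E_xG_x^2\,d\bar\mu+\frac{Cd\tau^2}{N}\cE .
\]
The measure $\bar\mu$ does not depend on $x$, so the first bound of Lemma~\ref{lem:resolvent} applies at each $z$. With \eqref{eq:tests}, it gives $\int\E_xG_x^2\,d\bar\mu\le8\tau V/N$. Substituting in \eqref{eq:cs},
\[
V\le C\Big(\frac{\tau\cE V}{N}\Big)^{1/2}+C\tau\sqrt{\frac dN}\,\cE+5\sqrt\tau\,\cE .
\]
Since $V<\infty$, the first term can be absorbed on the left at the price of a term $C\tau\cE/N$. Finally $1/N\le\sqrt{d/N}$. \qed

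\section{Proofs for Section~\ref{sec:dim}}

\subsection{Proof of Lemma~\ref{lem:instance}}

Choose $h$ uniformly from $\Gamma^N$ and put $\tau=64m^2$. For $j\ne0$ the products $jh_i$ are independent and uniform. We have $1-\cos(2\pi a/n)\ge8a^2/n^2$ for $|a|\le n/2$. Thus the character $\chi(x)=e^{2\pi\mathrm ijx/n}$ satisfies
\[
\E e^{-\tau\lambda_\chi}\le\Big(\frac1n+\sqrt{\frac{\pi}{8\tau}}\Big)^N\le\Big(\frac{0.09}{m}\Big)^N .
\]
The sum over $j\ne0$ has expectation at most $0.09^N\le e^{-N}/16$. So (i) fails with probability at most $1/16$.

Let $U$ be the set of $w\in\Z^N$ with $|w|\le m\sqrt N/10$. The unit cubes centered at these points lie in a ball of radius $(m/10+1/2)\sqrt N$. Therefore
\[
|U|\le\big(\sqrt{2\pi e}\,(m/10+1/2)\big)^N\le(0.44\,m)^N\le n/4 .
\]
A nonzero $w\in U$ is nonzero modulo $n$, since $m\sqrt N/10<n$. It therefore lies in $\Lambda$ with probability $1/n$. So with probability at least $3/4$ no such $w$ lies in $\Lambda$. Fix an $h$ for which both this and (i) hold. By (i), $h\ne0$.

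At most $n/4$ points of $\Gamma$ are within distance $m\sqrt N/10$ of a given point, which proves (ii).

For the diameter, lift $\xi_\tau$ to a walk on $\Z^N$. Its mean squared norm is $\tau N$, so $\varrho(0,\xi_\tau)\le16m\sqrt N$ with probability at least $3/4$. By \eqref{eq:mix}, every ball of that radius in $\Gamma$ has uniform measure at least $\frac34(1+e^{-2})^{-1}>\frac12$. Any two such balls meet, so $\Gamma$ has diameter at most $32m\sqrt N$. Every point of $\mathbb T$ is within $\sqrt N/2$ of $\Gamma$. This proves (iii).

For (iv), define
\[
\iota:(\Z/n\Z)^N\to\mathbb C^N=\R^{2N},\qquad \iota(w)=\frac n{2\pi}\big(e^{2\pi\mathrm iw_j/n}\big)_{j\le N}.
\]
Let $\nu_x$ be the uniform measure on $\{\iota(w):\langle h,w\rangle=x\}$. The distance $|\iota(w)-\iota(w')|$ depends only on $w-w'$. Hence
\[
\W(\nu_x,\nu_y)=\min\{|\iota(w)-\iota(0)|:\langle h,w\rangle=y-x\}.
\]
Indeed, every pair of support points is at least this far apart, and translation by a minimizer is a coupling that attains the bound. If $w$ is represented with $|w_j|\le n/2$, then $\frac2\pi|w|\le|\iota(w)-\iota(0)|\le|w|$. Since $n\Z^N\subset\Lambda$, we get $\frac2\pi\varrho\le\W\le\varrho$. \qed

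\subsection{Proof of Theorem~\ref{thm:lower}}

By Lemma~\ref{lem:instance}(iv), inequality \eqref{eq:dist} also holds for the set $X=\{\nu_x\}$ in place of $\Gamma$, with a constant that we call $c_0$.

(i) For $k<4$ the claim is trivial. Otherwise take $N=\lfloor k/2\rfloor$ and a prime $n$ so large that $m\ge\max\{100,\sqrt N\}$. Then $c_0/c_d(X)^2\le2\sqrt{d/N}$.

(ii) Let $n'$ be a prime in $[n/2,n]$. Put $m_1=\max\{100,2D^2/c_0\}$ and $N=\lfloor\log n'/\log m_1\rfloor$. If $N<2$, then $\log n\le C\log D$, and the claim follows from $d\ge1$. Otherwise apply Lemma~\ref{lem:instance} with $n'$, for which $m\ge m_1$, and add arbitrary points to reach $n$. If $c_d(X)\le D$, then $\sqrt{d/N}\ge c_0/(2D^2)$. Since $N\ge c\log n/\log D$, the claim follows. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}

Index the ordered pairs of distinct points of $X$ by $j=1,\dots,s$. Let $g$ be a standard Gaussian vector in $\R^N$, and let $q_x$ be the density of $x+\sigma g$ on $\mathbb T$. When a pair $(x,y)$ is fixed, we write $\varrho=\varrho(x,y)$ and let $\theta$ be a shortest vector from $x$ to $y$.

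\paragraph{Step 1} Separating functions.

For the $j$th pair $(x,y)$ there is a $1$-Lipschitz function $\varphi_j$ on $\mathbb T$ with
\begin{equation}\label{eq:sep}
\int\varphi_j\,(q_y-q_x)=\E[\varphi_j(y+\sigma g)-\varphi_j(x+\sigma g)]\ge\varrho/2 .
\end{equation}
If $\varrho\ge\rho/8$, take $\varphi_j=\varrho(x,\cdot)$. The expectation is then at least $\varrho-2\sigma\sqrt N=\varrho-\rho/16$.

If $\varrho<\rho/8$, use the fact that the ball of radius $\rho/4$ about $x$ is isometric to a Euclidean ball. Set $\varphi_j(x+w)=\langle w,\theta\rangle/|\theta|$ on that ball, and extend it to a $1$-Lipschitz function on $\mathbb T$. The difference in \eqref{eq:sep} equals $\varrho$ when $\sigma|g|\le\rho/8$, which has probability at least $15/16$. It is always at least $-\varrho$. This proves \eqref{eq:sep}.

Put $F_j(x)=\sqrt{2/\pi}\int\varphi_j\,q_x$ and $F=(F_1,\dots,F_s)$.

\paragraph{Step 2} Densities and fluxes.

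Given $w\in\mathbb T$ and $g$, draw a random vector $\zeta\in\{\pm1\}^s$ whose coordinates have means
\[
\E[\zeta_j\mid w,g]=|\nabla\varphi_j(w)|\operatorname{sign}\langle\nabla\varphi_j(w),g\rangle .
\]
This is defined for almost every $w$. Let $t_x$ be the law of $\zeta$ when $w\sim q_x$ is independent of $g$. For a pair $(x,y)$, define
\[
J(\eps)=\int_0^1\!\!\int_{\mathbb T}q_{x+r\theta}(w)\,\E\big[\langle\theta,g\rangle\one_{\zeta=\eps}\mid w\big]\,dw\,dr,\qquad\eps\in\{\pm1\}^s .
\]
Since $\E[\langle\theta,g\rangle\zeta_j\mid w]=\sqrt{2/\pi}\,\langle\nabla\varphi_j(w),\theta\rangle$, we have
\begin{equation}\label{eq:flux}
\sum_\eps J(\eps)\,\eps=F(y)-F(x),\qquad\sum_\eps|J(\eps)|\le\varrho .
\end{equation}
Projection onto the torus does not increase the $\chi^2$ divergence, so $\int q_{x+r\theta}^2/q_x\le e^{\varrho^2/\sigma^2}$ for $r\in[0,1]$. By the Cauchy--Schwarz inequality, conditionally on $\zeta$, we obtain for $\varrho\le\sigma$
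\begin{equation}\label{eq:chi}
\sum_\eps\frac{J(\eps)^2}{t_x(\eps)}\le e\varrho^2,\qquad
\sum_\eps\frac{(t_y(\eps)-t_x(\eps))^2}{t_x(\eps)}\le(e-1)\frac{\varrho^2}{\sigma^2}.
\end{equation}
Because $q_x>0$, the numerators vanish whenever $t_x(\eps)=0$. Such terms are omitted.

\paragraph{Step 3} Averaging over a box.

Let $B$ be a large integer and $Q=\{-1,\dots,B\}^s$. Let $\omega$ be the uniform distribution on $\{0,\dots,B-1\}^s$. For $f:Q\to\R$ and $b\in\{-1,0,1\}^s$, put
\[
D_bf=\sum_p\omega(p)\,[f(p+b)-f(p)] .
\]
Let $\mathbf e_j$ denote the coordinate vectors. If $f$ is $4$-Lipschitz for the $\ell_\infty$ norm, then
\begin{equation}\label{eq:box}
\Big|D_\eps f-\sum_j\eps_jD_{\mathbf e_j}f\Big|\le\frac{8s^2}{B},\qquad\eps\in\{\pm1\}^s .
\end{equation}
To see this, go from $p$ to $p+\eps$ one coordinate at a time. The $j$th step contributes $\eps_j$ times the average of $f(\cdot+\mathbf e_j)-f$ under a translate of $\omega$. The translation vector has $\ell_\infty$ norm at most $1$, so the translate is within $2s/B$ of $\omega$ in $\ell_1$.

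\paragraph{Step 4} The measures.

Number the points of $Q$. Also number the \emph{arcs}, which are the ordered pairs $(p,p')$ in $Q$ with $\|p-p'\|_\infty=1$, from $1$ to $a_*$. Put $S=B+10$. The $i$th point of $Q$ receives the segment $\{(r,Si,0):0\le r\le Sa_*\}$. If arc $a$ goes from the $i$th point to the $i'$th, attach to the $i$th segment the polygonal path through
\[
(Sa,Si,0),\quad(Sa,Si,S),\quad(Sa,Si',S),\quad(Sa,Si',1).
\]
The \emph{wire} of $p$ is its segment together with the attached paths. The \emph{gap} of arc $a$ is the open unit segment from $(Sa,Si',1)$ to $(Sa,Si',0)$.

Wires are connected. Two wires are at distance $1$ if their points are joined by an arc, and at distance at least $S$ otherwise. A gap is at distance at least $S$ from all other gaps, and from all wires except the two that it joins.

Choose a point $o_p$ on each wire. Let $\lambda_{p,\eps}$ be length measure on the gap of the arc $(p,p+\eps)$. Let $\eta$ be length measure on the wires plus $\sum_p\delta_{o_p}$. For large $M$, define
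\begin{align*}
\mu_x=M\eta&+\sigma\sum_{j,p}F_j(x)\,\omega(p)\big(\delta_{o_{p+\mathbf e_j}}-\delta_{o_p}\big)\\
&+\sigma^2\sum_{p,\eps}\omega(p)\,t_x(\eps)\Big(\lambda_{p,\eps}-\frac{\delta_{o_p}+\delta_{o_{p+\eps}}}2\Big).
\end{align*}
These measures are nonnegative and have a common total mass. Each puts mass $\sigma^2$ on the union of the gaps. Normalizing them multiplies all distances by the same factor, so we work with them as they are. Fix a pair $(x,y)$ and write $\W=\W(\mu_x,\mu_y)$.

\paragraph{Step 5} Upper bound.

Let $u$ be the test of Lemma~\ref{lem:test} for $(\mu_y,\mu_x)$. In this step $o(1)$ refers to $M\to\infty$, with $B$ fixed. The difference $\mu_y-\mu_x$ does not depend on $M$, so $\W$ stays bounded. The integral of $|\nabla u|^2$ along the wires is therefore $O(1/M)$. Since $\nabla u$ is $2$-Lipschitz, it is $o(1)$ uniformly on the wires. It follows that $u$ is constant up to $o(1)$ on each wire, and that $|\nabla u|\le3$ on the gaps.

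Put $f(p)=u(o_p)$. For large $M$, this function is $4$-Lipschitz on $Q$. Put also
\[
\gamma_{p,\eps}=\Big(\int|\nabla u|^2d\lambda_{p,\eps}\Big)^{1/2}\le3 .
\]
Both $|f(p+\eps)-f(p)|$ and $\big|\int u\,d\lambda_{p,\eps}-\frac12(f(p)+f(p+\eps))\big|$ are at most $\gamma_{p,\eps}+o(1)$. By \eqref{eq:flux} and \eqref{eq:box},
\[
\frac12\W^2\le\int u\,d(\mu_y-\mu_x)\le\sum_{p,\eps}\omega(p)\Big(\sigma|J(\eps)|+\sigma^2|t_y(\eps)-t_x(\eps)|\Big)\gamma_{p,\eps}+\frac{8\sigma\varrho s^2}B+o(1).
\]
Choose $B$, and then $M$, so that the last two terms total at most $\min\{\varrho^2,\sigma\varrho\}$ for every pair in $X$.

If $\varrho\ge\sigma$, the sum is at most $3\sigma\varrho+6\sigma^2$. Hence $\W^2\le20\sigma\varrho$.

If $\varrho\le\sigma$, use the bound
\[
\sigma^2\sum_{p,\eps}\omega(p)\,t_x(\eps)\,\gamma_{p,\eps}^2\le\int|\nabla u|^2d\mu_x\le4\W^2 .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:chi}, the sum is at most $2(\sqrt e+\sqrt{e-1})\varrho\W\le6\varrho\W$. Thus $\W^2\le12\varrho\W+2\varrho^2$, which gives $\W\le13\varrho$.

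\paragraph{Step 6} Lower bound.

Let $j$ be the index of $(x,y)$. Define $\phi$ to equal the coordinate $p_j$ on the wire of $p$, and to be affine along each gap. The last sum in the definition of $\mu_x$ integrates $\phi$ to zero. So \eqref{eq:sep} gives
\begin{equation}\label{eq:gain}
\int\phi\,d(\mu_y-\mu_x)=\sigma\big(F_j(y)-F_j(x)\big)\ge\sigma\varrho/3 .
\end{equation}
Let $H$ be the union of the gaps. For $z,z'$ on wires or gaps, we claim that
\begin{equation}\label{eq:point}
|\phi(z)-\phi(z')|\le13|z-z'|^2+|z-z'|\big(\one_H(z)+\one_H(z')\big).
\end{equation}
If both points lie on wires, then $|\phi(z)-\phi(z')|\le|z-z'|^2$. This follows from the distances between wires and from $B+1\le S$.

If $|z-z'|\ge1/2$, move each point that lies in a gap to the nearer end of that gap. This gives
\[
|\phi(z)-\phi(z')|\le1+(|z-z'|+1)^2\le13|z-z'|^2 .
\]

In the remaining case, $|z-z'|<1/2$ and one point, say $z$, lies in a gap. Then $z'$ lies in the same gap or on one of the two wires that it joins. These wires are at distance $1$, so the point of either wire nearest to $z$ is the corresponding end of the gap. Hence $|\phi(z)-\phi(z')|\le|z-z'|$, and \eqref{eq:point} is proved.

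Integrate \eqref{eq:point} against an optimal coupling. Using \eqref{eq:gain} and $\mu_x(H)=\mu_y(H)=\sigma^2$, we get
\[
\sigma\varrho/3\le13\W^2+2\sigma\W .
\]
Therefore $\W\ge c\min\{\varrho,\sqrt{\sigma\varrho}\}$. With Step 5, this completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor:sharp}}

Let $\mathbb T_N$ be the torus of Lemma~\ref{lem:instance} with $m\ge\max\{100,\sqrt N\}$. The lower bound is \eqref{eq:dist}. By Lemma~\ref{lem:instance}(iii), we have $\sigma\ge m/320$ and $\varrho\le33m\sqrt N$. Therefore
\[
cN^{-1/4}\varrho\le\min\{\varrho,\sqrt{\sigma\varrho}\}\le\varrho .
\]
Theorem~\ref{thm:upper} and the isometric inclusion $\cP_2(\R^3)\subset\cP_2(\R^d)$ give the upper bound. \qed

\section{Auxiliary Results}

\subsection{Optimality of quadratic couplings}

\begin{lemma}[Theorem 2.12, \cite{Vil}]\label{lem:ks}
Let $\pi$ be an optimal coupling of $\mu,\nu\in\cP_2(\R^d)$. There is a proper, lower semicontinuous convex function $\psi$ such that $z'$ is a subgradient of $\psi$ at $z$ for $\pi$-almost every $(z,z')$.
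\end{lemma}

\subsection{The Moreau envelope}

\begin{lemma}[\cite{Minty,Moreau}]\label{lem:moreau}
Let $\psi$ be a proper, lower semicontinuous convex function on $\R^d$, and put $\tilde\psi(w)=\min_z\{\psi(z)+|w-z|^2/2\}$. Then $\tilde\psi$ is differentiable, and $w\mapsto w-2\nabla\tilde\psi(w)$ is $1$-Lipschitz. Moreover, $\nabla\tilde\psi(z+z')=z'$ whenever $z'$ is a subgradient of $\psi$ at $z$.
\end{lemma}

\subsection{Markov type of Wasserstein space}

The following is Theorem 1(3) of \cite{Zol}, combined with Ball's theorem for Hilbert space \cite{Ball}.

\begin{lemma}[\cite{Ball,Zol}]\label{lem:markov}
Let $(x_j)_{j\ge0}$ be a stationary reversible Markov chain on a finite set, and let $x\mapsto\mu_x$ map that set into $\cP_2(\R^d)$. Then for every integer $T\ge0$,
\[
\E\,\W(\mu_{x_0},\mu_{x_T})^2\le T\,\E\,\W(\mu_{x_0},\mu_{x_1})^2 .
\]
\end{lemma}

\end{document}
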